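# List decoding weighted Reed–Muller codes on arbitrary grids, up to and beyond the Johnson radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geil and Thomsen list decode certain bivariate weighted Reed–Muller codes of relative distance $1-\rho$ from a fraction $\rho^{1/3}$ of correct symbols. We reach the Johnson bound $\rho^{1/2}$ in polynomial time for every monomial code on every grid, over every finite field, in any number of variables. In this generality the bound is optimal. In large characteristic and a fixed number of variables, we go further and decode from a fraction $O(\rho\log(1/\rho))$ of correct symbols.

## 1. Introduction

Let $\mathcal S=S_1\times\dots\times S_m\subseteq\mathbb F_q^m$, with $s_i=|S_i|\ge2$ and $n=|\mathcal S|$. A polynomial is *reduced* if its degree in each $X_i$ is less than $s_i$. Order exponents lexicographically, with the first coordinate most significant, and put $D(e)=\prod_i(s_i-e_i)$. The *footprint bound* [GT, §2] says that a nonzero reduced polynomial with leading exponent $e$ is nonzero on at least $D(e)$ points of $\mathcal S$.

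For a nonempty set $\mathcal E$ of reduced exponents, let $C(\mathcal E)$ be the code obtained by evaluating the span of $\{X^e:e\in\mathcal E\}$ on $\mathcal S$. Put
$$d=\min_{e\in\mathcal E}D(e),\qquad \rho=1-d/n .$$
The minimum distance is at least $d$, with equality if $\mathcal E$ is downward closed. These are the codes studied by Geil and Thomsen [GT]. They include ordinary and weighted Reed–Muller codes and Massey–Costello–Justesen codes.

### Previous results

The table gives the fraction of correct symbols that each decoder needs.

| Source | Codes | Agreement |
|---|---|---|
| Pellikaan–Wu [PW] | Reed–Muller, all $S_i=\mathbb F_q$ | $\sqrt\rho$ |
| Multivariate interpolation ([AS]; see [KK, §1.2]) | total degree below $s$, all $s_i=s$ | $\rho^{1/(m+1)}$ |
| Geil–Thomsen [GT, §6.2] | $m=2$, weights $(1,s_1/s_2)$, weighted degree at most $s_1-s_1/s_2$ | $\rho^{1/3}$ |
| Kim–Kopparty [KK], extended in [STV] | all downward closed $\mathcal E$ | $(1+\rho)/2$ |
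| **Theorem 1** | all | $\sqrt\rho$ |
| **Theorem 2** | fixed $m,\rho$; large $s_i$ and characteristic | $O_m(\rho\log(1/\rho))$ |

List decoding on general product sets is recorded as open in [BHKS, §1.3].

Radii beyond the Johnson bound are known in special cases. These include binary Reed–Muller codes of constant degree [GKZ] and, since 2026, Reed–Solomon codes over prime fields, which can be decoded up to capacity [BCPZZ, J, HKS].

Tensor codes are another such case. If a code has relative distance $\delta$ and list-decoding radius $\eta$, then its $m$-th tensor power can be list decoded to radius $\delta^{m-1}\eta-\varepsilon$ [GGR]. Combined with [GS], this gives Reed–Muller codes the radius $(1-\rho)^{m-1}(1-\sqrt\rho)-\varepsilon$, which is below their Johnson radius. Combined with [BCPZZ], it gives a larger radius than Theorem 2, but only a quasi-polynomial bound on the list size.

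### New results

A *weight* on a finite set $I$ is a function $w:I\times\mathbb F_q\to\mathbb Q_{\ge0}$, stored as the list of its nonzero entries. We use the standard inner product and Euclidean norm. A function $f:I\to\mathbb F_q$ is identified with the indicator of its graph. Thus $\langle w,f\rangle=\sum_xw(x,f(x))$, and $\langle f,g\rangle$ counts agreements.

**Theorem 1.** Given $\mathcal S$, $\mathcal E$, a nonzero weight $w$ on $\mathcal S$ and a rational $0<\varepsilon\le1$, one can list all $f\in C(\mathcal E)$ with
$$\langle w,f\rangle\ge\sqrt{n-d+\varepsilon}\;\|w\|\tag{1}$$
in expected time polynomial in $n$, $\log q$, $1/\varepsilon$ and the size of $w$. The exponent does not depend on $m$. In particular:

1. All codewords agreeing with a received word in more than $\sqrt{n(n-d)}$ positions can be listed in expected time $\operatorname{poly}(n,\log q)$.
2. The $q$-ary Johnson bound is reached in time $\operatorname{poly}(n,q)$. That is, one can list all codewords with at least $A$ agreements, for any integer $A$ with $n/q\le A\le n$ and $A^2+(n-A)^2/(q-1)>n(n-d)$.

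Randomness is used only to find roots of univariate polynomials. The algorithm is deterministic if time polynomial in $q$ is allowed.

**Theorem 2.** For each $m\ge2$ there is a constant $c_m$, and for each $0<\rho\le1/2$ a constant $s_0=s_0(m,\rho)$, with the following property. Suppose that all $s_i\ge s_0$ and that $\mathbb F_q$ has characteristic $p\ge s_0\max_i s_i$. Given $r:\mathcal S\to\mathbb F_q$, one can list, in deterministic time $q^{O_{m,\rho}(1)}$, all polynomials $f$ with $\deg_{X_i}f\le\rho s_i$ for all $i$ and
$$\langle r,f\rangle\ge c_m\,\rho\log(1/\rho)\,n .$$

Theorem 2 covers every $C(\mathcal E)$ with $d\ge(1-\rho)n$, because $D(e)\ge(1-\rho)n$ forces $e_i\le\rho s_i$. It beats the Johnson bound once $\rho$ is below a constant depending on $m$. Its running time is polynomial in $n$ when $q$ is.

To my knowledge, both theorems are new already for ordinary bivariate Reed–Muller codes on a general grid. I have not optimized the running times, whose exponents are large.

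**Example.** For the $[512,39,352]$ weighted Reed–Muller code on a $64\times8$ grid, the best entry in the tables of [GT] is 160 errors. Unique decoding corrects 175. Theorem 1 corrects 225.

**Sharpness.** By [AGG, Theorem 1.1], for a fixed prime power $b$ and $q=b^{4t}$, the full-length Reed–Solomon code of rate $b^{-2}$ has $q^{\Omega(\log q)}$ codewords at relative distance $1-b^{-1}+o(1)$ from some word. Adding dummy variables gives the same lists in Reed–Muller codes for every fixed $m$. So the radius in Theorem 1 cannot in general be increased by $\Omega(n)$.

Theorem 2 is optimal up to a factor $O_m(\log(1/\rho))$ in the agreement. Indeed, there are $\binom{s_i}{\lfloor\rho s_i\rfloor}$ products of $\lfloor\rho s_i\rfloor$ distinct factors $X_i-a$ with $a\in S_i$, and each agrees with the zero word in about $\rho n$ positions.

**The Joyner code.** [GT] also claims to correct 31 errors in the $[49,11,28]$ code over $\mathbb F_8$, which is far beyond Theorem 1. That claim cannot hold as a worst-case guarantee. An average ball of radius 31 contains more than $8^{-38}\binom{49}{31}7^{31}>80{,}000$ codewords, while the eight Guruswami–Sudan runs used there return at most nine words each.

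### Methods and credit

For Theorem 1 we recover leading coefficients from axis-parallel lines, as in [KK, STV]. The new ingredient is a *phantom*: a fractional word that scores as well as every polynomial we fail to list, yet is far from all polynomials. We construct it by norm minimization, as in the covering lemma of [JST]. A perceptron-style sieve then keeps the number of partial solutions small.

For Theorem 2 we run the hidden-derivative interpolation of [BCPZZ] along one generic direction, a device from [BHKS]. We solve the resulting differential equation as in [K]. The new ingredient is a zero estimate on grids for weighted multiplicities. Its first half follows the method of Philippon [P].

## 2. Proof of Theorem 1

A *fractional word* is a weight $\xi$ with $\sum_b\xi(x,b)\le1$ for every $x$. On $n$ positions it satisfies $\|\xi\|^2\le n$ and $\langle\xi,f\rangle\le n$. In this section $0<\gamma\le1$ is rational, and "polynomial time" allows polynomial dependence on $1/\gamma$.

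We use two known algorithms.

* **Convex quadratic programming** [KTK]. Given a polytope defined by rational inequalities, one can in polynomial time either find that it is empty or compute its point $\xi$ of least norm, which is rational. By convexity, every $\eta$ in the polytope satisfies
$$\langle\xi,\eta\rangle\ge\|\xi\|^2,\qquad\text{hence}\qquad\|\eta\|^2\ge\|\xi\|^2+\|\eta-\xi\|^2.\tag{2}$$
* **Soft Reed–Solomon decoding** [GS, KV]. Given $k\ge1$ and an integer weight $\mu$ on $S\subseteq\mathbb F_q$, one can list all $g$ with $\deg g\le k$ and $\langle\mu,g\rangle>\sqrt{k\sum\mu(\mu+1)}$. The expected time is polynomial in $k$, $\sum\mu$ and $\log q$.

We need the second algorithm in the following standard form.

**Lemma 3.** Let $|S|=s$ and $0\le k<s$, and let $w\ne0$ be a weight on $S$. At most $s/\gamma$ polynomials $g$ of degree at most $k$ satisfy $\langle w,g\rangle\ge\sqrt{k+\gamma}\,\|w\|$. They can be listed in polynomial time.

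*Proof.* Suppose there are $L\ge1$ of them. Cauchy–Schwarz, applied to $w$ and the sum of their indicators, gives $L^2(k+\gamma)\le Ls+L(L-1)k$. Hence $L\le s/\gamma$.

If $k=0$, try every constant occurring in the support of $w$. Otherwise let $N$ be the size of the support. Scale $w$ so that its largest entry is $8kN/\gamma$, and put $\mu=\lceil w\rceil$. Then
$$\sqrt{\textstyle\sum\mu(\mu+1)}\le\|w\|+2\sqrt N\le\Big(1+\frac{\gamma}{4k}\Big)\|w\|.$$
Since $k(1+\gamma/(4k))^2<k+\gamma$, soft decoding of $\mu$ finds every required $g$. ∎

### 2.1 One line

**Lemma 4.** Let $|S|=s$ and $0\le k<s$, and let $w$ be an integer weight on $S$. In polynomial time one can compute

* an integer $\theta\ge0$,
* the complete list $L=\{g:\deg g\le k,\ \langle w,g\rangle>\theta\}$, which has at most $3s^2/\gamma^2$ elements, and
* a fractional word $\pi$ such that
$$\langle w,\pi\rangle\ge\theta,\qquad\langle\pi,h\rangle\le\max(k,\deg h)+\gamma\quad\text{whenever }\deg h<s.\tag{3}$$

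We call a fractional word satisfying (3) a *phantom for $\theta$*.

*Proof.* Write $k_h=\max(k,\deg h)$. We first describe a test which, given an integer $\theta\ge1$, returns either a phantom for $\theta$ or the complete list
$$L_\theta=\{g:\deg g\le k,\ \langle w,g\rangle\ge\theta\}.$$

The test maintains a set $H$ of polynomials of degree less than $s$, initially empty. Let $B_H$ be the polytope of fractional words $\xi$ that vanish outside the support of $w$ and satisfy
$$\langle w,\xi\rangle\ge\theta,\qquad\langle\xi,h\rangle\le k_h\quad(h\in H).$$
If $g\in L_\theta\setminus H$, then $g$ agrees with each $h\in H$ in at most $k_h$ points. So the indicator of $g$, restricted to the support of $w$, belongs to $B_H$.

Consequently, if $B_H$ is empty then $L_\theta\subseteq H$, and we return $L_\theta$. Otherwise let $\xi$ be the point of least norm in $B_H$. It is nonzero because $\theta\ge1$.

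*Case 1: $\|\xi\|^2\ge k+\gamma$.* By (2), each $g\in L_\theta\setminus H$ satisfies
$$\langle\xi,g\rangle\ge\|\xi\|^2\ge\sqrt{k+\gamma}\,\|\xi\|.$$
Lemma 3, applied to $\xi$, finds all these $g$. We return $L_\theta$.

*Case 2: $\|\xi\|^2<k+\gamma$.* Any $h$ with $\langle\xi,h\rangle>k_h+\gamma$ satisfies $\langle\xi,h\rangle\ge\sqrt{k_h+\gamma}\,\|\xi\|$. So Lemma 3, run with each degree bound $k,\dots,s-1$, finds all such $h$. If there is none, we return the phantom $\xi$. Otherwise we add one such $h$ to $H$ and repeat.

After an addition, the next point $\xi'$ of least norm, if it exists, satisfies $\langle\xi-\xi',h\rangle>\gamma$. Since $\|h\|^2=s$, inequality (2) gives $\|\xi'\|^2>\|\xi\|^2+\gamma^2/s$. Squared norms are at most $s$, so there are at most $s^2/\gamma^2+1$ additions. A returned list therefore has at most $s^2/\gamma^2+1+s/\gamma\le3s^2/\gamma^2$ elements.

Finally, $0$ is a phantom for $\theta=0$, and $L_\theta$ is empty for $\theta=1+\sum w$. Bisect this interval, always keeping a phantom at the lower end and a complete list at the upper end. This ends with a phantom for some $\theta$ and the list $L_{\theta+1}$. That list equals $L$, because $w$ is integral. ∎

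### 2.2 One coefficient

Let $\mathcal P_e$ be the space of reduced polynomials all of whose exponents are at most $e$ in the lexicographic order. The next lemma computes a fractional substitute for the best-scoring element of $\mathcal P_e$.

**Lemma 5.** Given an integer weight $w$ on $\mathcal S$ and a reduced exponent $e$, one can compute in polynomial time an element $a\in\mathbb F_q$ and a fractional word $\xi$ such that:

* **(a)** $\langle w,\xi\rangle\ge\langle w,f\rangle$ for all $f\in\mathcal P_e$.
* **(b)** If $h$ is reduced and $h-aX^e$ is nonzero with leading exponent $\nu\succeq e$, then $\langle\xi,h\rangle\le n-D(\nu)+m\gamma n$.

*Proof.* We use induction on $m$. For $m=0$ there is one position and $D=1$. Take $a$ to be a symbol of largest weight and $\xi$ its indicator.

For $m\ge1$ write $\mathcal S=S_1\times\mathcal S'$, $n'=|\mathcal S'|$, $e=(k,e')$ and $\nu=(\nu_1,\nu')$. A subscript $y\in\mathcal S'$ denotes restriction to the line $S_1\times\{y\}$.

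*Construction.* Apply Lemma 4 to each $w_y$ with degree bound $k$, obtaining $\theta_y$, $L_y$ and $\pi_y$. For $b\in\mathbb F_q$ define $\zeta_{y,b}$ and $w'(y,b)$ as follows.

* If some member of $L_y$ has $X_1^k$-coefficient $b$, let $\zeta_{y,b}$ be such a member with the largest score. Put $w'(y,b)=\langle w_y,\zeta_{y,b}\rangle-\theta_y$.
* Otherwise put $\zeta_{y,b}=\pi_y$ and $w'(y,b)=0$.

In both cases, every $g$ of degree at most $k$ with $X_1^k$-coefficient $b$ satisfies
$$\langle w_y,g\rangle\le\theta_y+w'(y,b)\le\langle w_y,\zeta_{y,b}\rangle.\tag{4}$$
Apply the induction hypothesis to $w'$ and $e'$, obtaining $a$ and $\xi'$. Return $a$ and the fractional word $\xi$ given by the convex combinations
$$\xi_y=\sum_b\xi'(y,b)\,\zeta_{y,b}+\Big(1-\sum_b\xi'(y,b)\Big)\pi_y .$$

*Proof of (a).* Let $f\in\mathcal P_e$. It has $X_1$-degree at most $k$, and its $X_1^k$-coefficient $f'$ lies in $\mathcal P_{e'}$. By (4), (3) and induction,
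$$\langle w,f\rangle\le\sum_y\theta_y+\langle w',f'\rangle\le\sum_y\theta_y+\langle w',\xi'\rangle\le\langle w,\xi\rangle .$$

*Proof of (b) when $\nu_1>k$.* The $X_1^{\nu_1}$-coefficient of $h$ has leading exponent $\nu'$. By the footprint bound, $h_y$ has degree exactly $\nu_1$ for at least $D(\nu')$ points $y$. At these points $h_y$ differs from every member of $L_y$. Together with (3), this gives $\langle\xi_y,h_y\rangle\le\nu_1+\gamma$. At the other points $\langle\xi_y,h_y\rangle\le s_1$. Hence
$$\langle\xi,h\rangle\le n-(s_1-\nu_1)D(\nu')+\gamma n'=n-D(\nu)+\gamma n'.$$

*Proof of (b) when $\nu_1=k$.* Now $h$ has $X_1$-degree at most $k$. Its $X_1^k$-coefficient $h'$ satisfies the hypothesis of (b) for $a$, $e'$ and $\nu'$. The inner product of $h_y$ with $\pi_y$ is at most $k+\gamma$. The same holds for $\zeta_{y,b}$ whenever $b\ne h'(y)$. Therefore
$$\langle\xi_y,h_y\rangle\le k+\gamma+(s_1-k)\,\xi'(y,h'(y)).$$
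Summing over $y$ and using induction,
$$\langle\xi,h\rangle\le(k+\gamma)n'+(s_1-k)\big(n'-D(\nu')+(m-1)\gamma n'\big)\le n-D(\nu)+m\gamma n .$$

*Running time.* Each level makes a single recursive call, so Lemma 4 is used at most $n$ times in total. Every derived weight is integral, is bounded by $n\max w$, and has at most $3n^2/\gamma^2$ nonzero entries per position. Thus all calls to Lemma 4 have inputs of polynomial size, uniformly in $m$. The product of the denominators of all the phantoms is a common denominator for all the fractional words constructed. So these have polynomial size too. ∎

### 2.3 The sieve

**Lemma 6.** Let $\mathcal F$ be an unknown set of words satisfying (1), each carrying a label $\lambda(f)$. Suppose an oracle, given an integer weight $v$, returns a label $\ell$ and a fractional word $\xi$ such that for all $f\in\mathcal F$:

* **(i)** $\langle v,\xi\rangle\ge\langle v,f\rangle$.
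* **(ii)** If $\lambda(f)\ne\ell$, then $\langle\xi,f\rangle\le n-d+\varepsilon/2$.

Then one can make $N=\lceil8n/\varepsilon\rceil$ queries of polynomial size whose answers include every label $\lambda(f)$ with $f\in\mathcal F$.

*Proof.* Put $\beta=\sqrt{n-d+\varepsilon}$ and $\kappa=n-d+\varepsilon/2$. Let $v_0$ be a positive rational multiple of $w$ whose norm $R$ satisfies $|R-N\beta|\le1$. For $t=0,\dots,N-1$, query $\lfloor v_t\rfloor$, receive $(\ell_t,\xi_t)$, and set
$$v_{t+1}=\max(v_t-\xi_t,0)$$
entrywise. Every query is supported within the support of $w$ and has entries at most $R$.

Suppose that $\lambda(f)$ is never returned, for some $f\in\mathcal F$. By (1) and (ii), $\langle v_t,f\rangle\ge\beta R-t\kappa$. By (i),
$$\langle v_t,\xi_t\rangle\ge\langle\lfloor v_t\rfloor,\xi_t\rangle\ge\langle\lfloor v_t\rfloor,f\rangle\ge\beta R-t\kappa-n .$$
Also $\|v_{t+1}\|^2\le\|v_t\|^2-2\langle v_t,\xi_t\rangle+n$. Summing over $t$ gives
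$$0\le\|v_N\|^2\le R^2-2N\beta R+N^2\kappa+3Nn=(R-N\beta)^2-\frac{N^2\varepsilon}2+3Nn\le1-Nn<0,$$
a contradiction. ∎

### 2.4 The decoder

List $\mathcal E$ in decreasing order as $e^{(1)}\succ e^{(2)}\succ\cdots$. Let $f^{[i]}$ be the part of $f$ supported on the first $i$ exponents. Let $\mathcal F$ be the set of codewords satisfying (1), and put $\gamma=\varepsilon/(2mn)$.

We compute nonempty sets $P_i$, each consisting of at most $N$ polynomials supported on the first $i$ exponents, such that $f^{[i]}\in P_i$ for all $f\in\mathcal F$. Start with $P_0=\{0\}$.

Given $P_{i-1}$, put $e=e^{(i)}$ and $\lambda(f)=f^{[i]}$. Answer an oracle query $v$ as follows.

1. For each $g\in P_{i-1}$, apply Lemma 5 to $e$ and the shifted weight $(x,b)\mapsto v(x,b+g(x))$. Call the result $(a_g,\xi_g)$.
2. Shift back by setting $\tilde\xi_g(x,b)=\xi_g(x,b-g(x))$.
3. Choose $g$ maximizing $\langle v,\tilde\xi_g\rangle$. Return $\ell=g+a_gX^e$ and $\tilde\xi_g$.

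To check (i), let $f\in\mathcal F$ and $g^*=f^{[i-1]}\in P_{i-1}$. Then $f-g^*\in\mathcal P_e$, so Lemma 5(a) gives
$$\langle v,f\rangle\le\langle v,\tilde\xi_{g^*}\rangle\le\langle v,\tilde\xi_g\rangle.$$

To check (ii), suppose $f^{[i]}\ne\ell$. Then the leading exponent $\nu$ of $(f-g)-a_gX^e=f-\ell$ is one of $e^{(1)},\dots,e^{(i)}$. So $\nu\succeq e$ and $D(\nu)\ge d$. Lemma 5(b) gives
$$\langle\tilde\xi_g,f\rangle=\langle\xi_g,f-g\rangle\le n-d+\varepsilon/2,$$
where $f-g$ is the difference of polynomials.

Lemma 6 therefore yields $P_i$. At the end we output the members of $P_{|\mathcal E|}$ that satisfy (1). The algorithm makes at most $nN^2$ calls to Lemma 5, all of polynomial size.

For statement 1, let $w$ be the received word $r$ and take $\varepsilon=1/n$. An integer $A>\sqrt{n(n-d)}$ satisfies $A^2\ge n(n-d+\varepsilon)$, which gives (1).

For statement 2, give the symbol $r(x)$ weight $A$ and every other symbol weight $(n-A)/(q-1)\le A$. Put $\Phi=A^2+(n-A)^2/(q-1)$. Then $\|w\|^2=n\Phi$, and a word with at least $A$ agreements has score at least $\Phi$. So (1) holds with $\varepsilon=1/(nq)$. This proves Theorem 1. ∎

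## 3. Proof of Theorem 2

Let $z_2,\dots,z_m$ be indeterminates. Put $K=\mathbb F_q(z_2,\dots,z_m)$ and $z=(1,z_2,\dots,z_m)$. Around a point $b\in\overline K^m$ we use the coordinates
$$X=b+Tz+U,\qquad U=(0,U_2,\dots,U_m).$$

Fix an integer $u\ge1$. In this section, weights are weights of monomials: $T$ has weight $1$ and each $U_i$ has weight $u$. For a polynomial $R$, let $\operatorname{ord}_bR$ be the least weight of a monomial occurring in $R(b+Tz+U)$. Call $b$ *flat* for $R$ if $R(b+Tz)$ is identically zero.

### 3.1 A zero estimate

We use two standard facts over $\overline K$. The multiplicity of an isolated common zero $b$ of $m$ polynomials is the dimension of the quotient of the local ring $\mathcal O_b$ by these polynomials.

**Bézout's inequality in $(\mathbb P^1)^m$** [F, §12.2]. If the $j$-th polynomial has degree at most $t_js_i$ in each $X_i$, then the multiplicities of the isolated common zeros sum to at most $m!\,t_1\cdots t_m\,n$.

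**The associativity formula** [M, Theorems 14.7 and 17.11]. Let $F=(F_1,\dots,F_c)$ and $G=(G_1,\dots,G_{m-c})$ have an isolated common zero $b$. Its multiplicity is
$$\sum_V\ell_V\,e(G;\mathcal O_{V,b}).\tag{5}$$
The sum runs over the components $V$ of the zero set $Z(F)$ through $b$, and $\ell_V$ is the length of $\overline K[X]/(F)$ localized at $V$. Each Hilbert–Samuel multiplicity $e(G;\mathcal O_{V,b})$ is at least $1$. It equals $1$ if $G$ generates the maximal ideal of $\mathcal O_{V,b}$.

In the next two lemmas $m\ge1$, and we assume
$$0\ne R\in K[X],\qquad\deg_{X_i}R\le\Delta s_i\ \text{ for all }i,\qquad p>\Delta\sum_i s_i.\tag{6}$$

**Lemma 7.** There is a constant $A_m$, depending only on $m$, such that for every $M>0$ the number of non-flat points $a\in\mathcal S$ with $\operatorname{ord}_aR\ge M$ is at most
$$A_m\,n\sum_{c=1}^m(\Delta/M)^c\,u^{c-1}.$$

*Proof.* Expand $R(X+Tz+U)=\sum_\sigma R_\sigma(X)\,\sigma$ over the monomials $\sigma$ in $T$ and $U$. The Hasse derivatives $R_\sigma$ obey the degree bounds in (6). Since $(R_\sigma)_\tau$ is an integer multiple of $R_{\sigma\tau}$,
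$$\operatorname{ord}_bR_\sigma\ge\operatorname{ord}_bR-\operatorname{wt}\sigma.\tag{7}$$

Put $N=M/(m+1)$. For $0\le j\le m$ let
$$Z_j=\{b\in\overline K^m:\operatorname{ord}_bR>jN\}.$$
This is the common zero set of the $R_\sigma$ with $\operatorname{wt}\sigma\le jN$.

Each point $a$ being counted lies in $Z_m\subseteq\dots\subseteq Z_0$, and $\dim Z_0\le m-1$. So two consecutive local dimensions coincide:
$$\dim_aZ_j=\dim_aZ_{j+1}=m-c$$
for some $0\le j<m$ and $1\le c\le m$. Fix $(j,c)$, and let $\mathcal A$ be the set of counted points for which this holds.

Let $F_1,\dots,F_c$ be general linear combinations of the $R_\sigma$ with $\operatorname{wt}\sigma\le jN$. Let $G_1,\dots,G_{m-c}$ be general linear combinations of the $m$ polynomials $\prod_{x\in S_i}(X_i-x)$. All of them vanish on $\mathcal A$.

Each successive equation lowers the local dimension by one at every $a\in\mathcal A$. For the $F_i$, this holds because a component through $a$ of dimension greater than $m-c$ cannot lie in $Z_j$. For the $G_i$, it holds because a component of positive dimension cannot lie in $\mathcal S$. Thus $\dim_aZ(F)=m-c$, and $a$ is an isolated zero of $(F,G)$.

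Fix $a\in\mathcal A$ and a component $V$ of $Z_{j+1}$ through $a$ of dimension $m-c$. Then $V$ is also a component of $Z(F)$. By (5), $a$ has multiplicity at least $\ell_V$ as a zero of $(F,G)$. We claim that
$$\ell_V\ge\frac{N^c}{c!\,u^{c-1}}.\tag{8}$$

Let $\mathfrak p$ be the ideal of $V$, and let $\partial$ be the derivative in direction $z$. Note that $R\in\mathfrak p$. If $\partial\mathfrak p\subseteq\mathfrak p$, then $\partial^iR(a)=0$ for all $i$. Since $\deg R<p$, this would make $a$ flat. So some $P\in\mathfrak p$ has $\partial P\notin\mathfrak p$.

Choose a smooth point $b$ of $V$ that lies on no other component of $Z(F)$ and has $\partial P(b)\ne0$. Then $z$ is not tangent to $V$ at $b$. Hence $z$, together with suitable $c-1$ of the coordinate directions $U_2,\dots,U_m$, spans a complement of the tangent space. Let $G'$ consist of the other $m-c$ coordinates $U_i$, centered at $b$. They generate the maximal ideal of $\mathcal O_{V,b}$, so (5) gives
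$$\ell_V=\dim\mathcal O_b/(F,G').$$

Since $b\in Z_{j+1}$, inequality (7) gives $\operatorname{ord}_bF_i>N$ for every $i$. So the monomials of weight at most $N$ in $T$ and the $c-1$ chosen $U_i$ are linearly independent in this quotient. Their number is at least the volume of the corresponding simplex, which proves (8).

Bézout's inequality now gives $|\mathcal A|\,N^c/(c!\,u^{c-1})\le m!\,\Delta^c\,n$. Summing over $(j,c)$ proves the lemma. ∎

The genericity of $z$ is what controls the flat points.

**Lemma 8.** Fix $m$, $\Delta$ and $\eta>0$. If all $s_i$ are sufficiently large in terms of these three parameters, then every $R$ satisfying (6) has at most $\eta n$ flat points in $\mathcal S$.

*Proof.* We use induction on $m$. For $m=1$ there are no flat points.

Let $m\ge2$. View $R(Tz+U)$ as a polynomial in $T$, and let $P(U_2,\dots,U_m)$ be a nonzero coefficient. Then $\deg_{U_i}P\le\Delta s_i$.

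Write $(z_2,\dots,z_m)=tz'$ with $t=z_2$. Then $z'$ is a generic direction in $m-1$ variables, and $K=K'(t)$ with $K'=\mathbb F_q(z')$. Scale $P$ so that its coefficients lie in $K'[t]$ and $P_0=P|_{t=0}$ is nonzero.

If $(a_1,a')\in\mathcal S$ is flat, then $R$ vanishes on the line in direction $z$ through $(0,\,a'-a_1tz')$. Hence $P(a'-a_1tz')=0$.

Let $N$ be a positive integer, chosen below. Call $a'\in S_2\times\dots\times S_m$ *heavy* if $(a_1,a')$ is flat for at least $N$ values $a_1\in S_1$. For heavy $a'$, the polynomial $P(a'+Tz')\in K'[t][T]$ is divisible by a product of $N$ distinct monic factors $T+a_1t$. Setting $t=0$ shows that
$$T^N\mid P_0(a'+Tz').$$
Thus $\operatorname{ord}_{a'}P_0\ge N$, where the order is taken with direction $z'$ and $u=N$.

Apply Lemma 7 to $P_0$ with $M=u=N$, and apply the induction hypothesis to $P_0$ with $\eta/3$. The fraction of heavy $a'$ is then at most
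$$\frac{A_{m-1}}N\sum_{c=1}^{m-1}\Delta^c+\frac\eta3 .$$
Choose $N$ so that the first term is at most $\eta/3$. Flat points with $a'$ not heavy form a fraction at most $N/s_1$ of $\mathcal S$. This is at most $\eta/3$ when $s_1$ is large. ∎

### 3.2 Interpolation

Write $H_u=\sum_{j=1}^u1/j$, and let $u$ be the largest integer with $uH_u\rho\le1$. Then $1\le u\le1/\rho$, and maximality gives
$$1/u\le2/(u+1)<2\rho H_{u+1}=O(\rho\log(1/\rho)).\tag{9}$$

Define two sets of exponent vectors $c\in\mathbb Z_{\ge0}^u$:
$$\Gamma=\Big\{c:\sum_j jc_j\le u^3,\ \sum_j c_j\le2u^2H_u\Big\},\qquad\Omega=\Big\{c:\sum_j jc_j\le u^3+u^2\Big\}.$$
We claim that
$$|\Omega|<15\,|\Gamma|.\tag{10}$$

Let $v$ be the volume of the simplex $\{x\in\mathbb R_{\ge0}^u:\sum jx_j\le u^3\}$. The mean of $x_j$ on this simplex is $u^3/(j(u+1))$, so the mean of $\sum x_j$ is less than $u^2H_u$. By Markov's inequality, at least half of the simplex has $\sum x_j\le2u^2H_u$. Rounding down maps this part into $\Gamma$, so $|\Gamma|\ge v/2$.

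The unit cubes based at the points of $\Omega$ lie in the simplex $\sum jx_j\le u^3+2u^2$. So $|\Omega|\le(1+2/u)^uv<7.5\,v$. This proves (10).

We seek a nonzero $Q\in K[X,Y_0,\dots,Y_u]$ in the span of the monomials
$$X^eY_0^bY_1^{c_1}\cdots Y_u^{c_u},\qquad 0\le e_i<4us_i,\quad 0\le b<u^2,\quad c\in\Gamma.$$
There are $4^mu^{m+2}|\Gamma|\,n$ unknown coefficients.

For each $a\in\mathcal S$, substitute into $Q$
$$X=a+Tz+U,\qquad Y_0=r(a)+E-\sum_{j=1}^u(-T)^jY_j.\tag{11}$$
Give the new variable $E$ weight $u$, and give $Y_1,\dots,Y_u$ weight $0$. We require that every monomial of weight less than $u^2$ has coefficient zero.

In such a monomial, the exponent of $T$ is less than $u^2$. The exponents of the $m$ variables $U_2,\dots,U_m,E$ are less than $u$. Each factor $Y_j$ introduced by (11) comes with a factor $T^j$, so the monomial can occur only if its $Y$-exponent lies in $\Omega$.

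Hence there are at most $u^{m+2}|\Omega|\,n$ homogeneous linear conditions in total. By (10) and $4^m\ge16$, a nonzero solution $Q$ exists. The system has size $O_{m,\rho}(n)$, and its entries are polynomials of bounded degree in $z_2,\dots,z_m$. For fixed $m$ and $\rho$, fraction-free elimination finds $Q$ in polynomial time.

For $f\in\mathbb F_q[X]$, define $f_j\in K[X]$ by $f(X+Tz)=\sum_jf_j(X)T^j$. Write $Q[f]=Q(X,f_0,\dots,f_u)$.

**Lemma 9.** For suitable $c_m$ and $s_0$, every $f$ sought in Theorem 2 satisfies $Q[f]=0$.

*Proof.* The total $Y$-degree of $Q$ is at most $3u^2H_u$, and $\deg_{X_i}f_j\le\rho s_i$. Hence
$$\deg_{X_i}Q[f]\le4us_i+3u^2H_u\rho s_i\le7us_i.\tag{12}$$

Suppose $f(a)=r(a)$, and put $X=a+Tz+U$. Then $\sum_{j\ge0}(-T)^jf_j(X)=f(a+U)$. So (11) holds with $Y_j=f_j(X)$ and
$$E=f(a+U)-f(a)-\sum_{j>u}(-T)^jf_j(X).$$
Every monomial of this expression has weight at least $u$. The conditions imposed on $Q$ therefore give $\operatorname{ord}_aQ[f]\ge u^2$.

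Suppose $Q[f]\ne0$. For large $s_0$, condition (6) holds for $R=Q[f]$ and $\Delta=7u$. Apply Lemma 7 with $M=u^2$ and Lemma 8 with $\eta=1/u$. They show that the number of agreements is at most
$$\Big(1+A_m\sum_{c=1}^m7^c\Big)\frac nu.$$
By (9), this is less than $c_m\rho\log(1/\rho)\,n$ for a suitable $c_m$, a contradiction. ∎

### 3.3 Solving $Q[f]=0$

Take $s_0$ large enough that $p$ exceeds both $3u^2H_u$ and $7u\sum s_i$.

Put $Q_0=Q$. As long as $Q_i$ involves one of the variables $Y_j$, let $Q_{i+1}$ be its partial derivative with respect to the one of largest index. Each $Q_i$ is nonzero, because its $Y$-degree is less than $p$. After at most $3u^2H_u$ steps we reach a nonzero polynomial in $X$ alone.

So for each sought $f$ there is an $i$ with $Q_i[f]=0$ and $Q_{i+1}[f]\ne0$. Let $Y_j$ be the variable differentiated at this step. The bound (12) also holds for $Q_{i+1}[f]$, so its individual degrees are less than $q$. Hence $Q_{i+1}[f](b)\ne0$ for some $b\in\mathbb F_q^m$.

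Write $f(b+Tz)=\sum_l\varphi_lT^l$. Here $\varphi_l$ is the homogeneous part of degree $l$ of $f(b+X)$, evaluated at $z$. It determines that part, since $z_2,\dots,z_m$ are indeterminates. Moreover,
$$f_t(b+Tz)=\sum_{l\ge t}\binom lt\varphi_lT^{l-t}.$$
For $l>j$, the coefficient of $T^{l-j}$ in the identity $Q_i[f](b+Tz)=0$ therefore reads
$$\binom lj\,Q_{i+1}(b,\varphi_0,\dots,\varphi_j)\,\varphi_l+\big(\text{an expression in }\varphi_0,\dots,\varphi_{l-1}\big)=0.\tag{13}$$
The factor multiplying $\varphi_l$ is nonzero for $j<l\le\rho\sum s_i$, by the choice of $b$ and because $l<p$. So $\varphi_0,\dots,\varphi_j$ determine $f$.

The algorithm tries every $i$, every $b\in\mathbb F_q^m$, and every choice of the coefficients of $f(b+X)$ in degrees at most $j$. This makes at most
$$3u^2H_u\;q^{\,m+\binom{u+m}{m}}$$
trials. In each trial it computes the remaining $\varphi_l$ from (13). It abandons the trial if the multiplying factor vanishes, or if some $\varphi_l$ is not a polynomial in $z_2,\dots,z_m$ of degree at most $l$. It keeps the resulting $f$ if the degree and agreement conditions hold.

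For fixed $m$ and $\rho$, each trial takes time polynomial in $n$ and $\log q$. Since $n\le q^m$, the total time is $q^{O_{m,\rho}(1)}$. This proves Theorem 2. ∎
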